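\documentclass[12pt]{amsart}
\title{Quadratically closed does not imply large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Gg}{\mathbb{G}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\pc}{{(p')}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
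\newtheorem*{thmD}{Theorem D}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
Fix a prime $p$.
We show that the maximal prime-to-$p$ Galois extension of $\Ff_p^{\alg}(s,t)$ is not large.
This field has no proper extensions of degree less than $p$, and each of its elements has an $n$th root for every $n$ prime to $p$.
It follows that every first-order sentence true in $\Cc$ is true in an infinite field which is not large.
We also show that Hensel's lemma in bounded degree does not imply largeness, and that for each $\exists\forall\exists$-sentence and all sufficiently large $p$, if the sentence holds in an infinite field of characteristic $p$ then it holds in one which is not large.
The proofs use a curve whose point at infinity cannot be reached along any divisor of a tame cover.
Our fields are imperfect, and the corresponding questions in characteristic zero remain open.
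\end{abstract}

\maketitle

\section{Introduction}
A field $K$ is \textbf{large}, or \emph{ample}, when it has the following two equivalent properties.
\begin{enumerate}[leftmargin=*]
\item A smooth curve over $K$ has either no $K$-points or infinitely many.
\item A plane curve over $K$ with a nonsingular $K$-point has infinitely many $K$-points.
\end{enumerate}

Pop~\cite{pop-embedding} isolated this class and solved the regular inverse Galois problem for it.
There are three classical sources of large fields: pseudo-algebraically closed fields, fraction fields of henselian local domains that are not fields~\cite{efroymson,Pophenselian}, and fields whose absolute Galois group is pro-$\ell$ for a prime $\ell$~\cite{CT,Jarden}.
Johnson, Tran, Walsberg, and Ye~\cite{LIH} proved that the second source accounts for every large field up to elementary equivalence.

\medskip
Each of these three conditions supplies solutions to equations of unbounded degree.
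Several of the main open problems in the subject ask how little is really needed.
Call $K$ \textbf{bounded} if it has finitely many separable extensions of each degree.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item Koenigsmann conjectured that all infinite bounded fields are large; see \cite{JK} and \cite[\S11]{LIH}.
\item Bary-Soroker and Fehm asked whether $K$ is large when $K^\times$ is divisible~\cite[\S6]{BSF}.
\item The authors of \cite{LIH} ask for a field of characteristic zero that is neither large nor Hilbertian.
\end{enumerate}
These problems share an obstacle.
A field that is closed under square roots, for example, contains towers of unbounded depth and unbounded ramification, so the Riemann--Hurwitz formula no longer bounds the heights of points.
The constructions of infinite non-large fields in \cite{JY,MR,Srinivasan} choose each extension so as to avoid new points on a given curve, and this is not possible when the extensions are prescribed.
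We give an obstruction which is insensitive both to depth and to ramification indices.

\begin{thmA}
Let $k$ be a field of characteristic $p$, and let $T$ be the compositum of all finite Galois extensions of the rational function field $k(s,t)$ of degree prime to $p$.
Then the only solution in $T$ of
\[
y^{p^2} = x + s x^p + t^p x^{p^2}
\]
is $(0,0)$, so $T$ is not large.
Furthermore:
\begin{enumerate}[leftmargin=*]
\item Every proper finite Galois extension of $T$ has degree divisible by $p$, and $T$ has no proper extension of degree less than $p$.
\item If $k$ is algebraically closed then every element of $T$ is an $n$th power for every $n$ prime to $p$.
\item No finite extension of $T$ is large.
\end{enumerate}
\end{thmA}

Thus for every $n$ there is a non-large field over which all polynomials of degree at most $n$ split.
By Corollary~\ref{cor:C}, \emph{every sentence true in $\Cc$ is true in an infinite non-large field}.
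This parallels Ziegler's theorem that no finite part of the theory of $\Cc$ is decidable~\cite{Ziegler}.

\medskip
Part (2) answers (ii) negatively if one asks only for the radicals that are separable, which are the ones available in every separably closed field.
It also shows that $T$ fails Hilbert's irreducibility theorem for a separable polynomial, namely $y^\ell - x$ for a prime $\ell \ne p$.
Part (1) should be compared with the theorem of Colliot-Th\'el\`ene and Jarden, which gives largeness when the degrees of all finite Galois extensions are \emph{powers} of $p$.
We see that ``powers'' cannot be relaxed to ``multiples'', even for the proper extensions alone.
Johnson~\cite{Johnson} has conjectured that largeness also holds when none of these degrees is a multiple of $p$; our examples do not bear on that conjecture.

\medskip
Theorem~A is a case of a more general result.
Let $X$ be a normal projective variety with function field $K$.
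An algebraic extension $L/K$ is \textbf{residually separable over $X$} if all of its residue field extensions above the prime divisors of $X$ are separable.
This includes every extension that is tamely ramified along the divisors of $X$.
No bound is placed on the ramification indices or on the set of ramified divisors.

\begin{thmB}
Let $X$ be an integral normal projective variety of positive dimension over a field $k$ of characteristic $p$, with function field $K$.
Suppose that $\dim X \ge 2$ or that $k$ is imperfect.
Then there is a smooth curve over $K$ which has exactly one $L$-point for every algebraic extension $L/K$ that is residually separable over $X$.
In particular, no such $L$ is large.
\end{thmB}

The hypothesis is sharp.
If $X$ is a curve over a perfect field then its residue fields are perfect, so the separable closure of $K$ is residually separable over $X$, and it is large.

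\medskip
The idea of the proof is easy to describe for the curve in Theorem~A.
This curve has a compactification with one point at infinity, whose residue field is $K(s^{1/p},t^{1/p})$.
A non-zero solution must have a pole along some divisor, and there both $s$ and $t$ become $p$th powers.
But a divisor in the plane is cut out by one equation, so at most one of the differentials $ds, dt$ can vanish along it.
Separable extensions of the residue field do not change this.

\medskip
Our third theorem concerns the implication ``henselian implies large''.
It shows that Hensel's lemma is needed in unbounded degree.

\begin{thmC}
For every field $k$ of characteristic $p$ there is a discrete valuation ring with residue field $k$ which satisfies Hensel's lemma for all polynomials of degree less than $p$, and whose fraction field is not large.
\end{thmC}

This gives an Ax--Kochen theorem with non-large fields in place of $\Ff_p(\!(t)\!)$; see Corollary~\ref{cor:AK}.
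The last theorem extends these examples to arbitrary finite sets of closure conditions.
An \textbf{$\exists\forall\exists$-sentence} is a sentence $\exists w \,\forall x \,\exists y \,\psi(w,x,y)$ in the language of rings, where $w,x,y$ are tuples and $\psi$ is quantifier-free.

\begin{thmD}
For every $\exists\forall\exists$-sentence $\varphi$ there is $d$ such that the following holds for all primes $p > d$.
If $\varphi$ is true in an infinite field of characteristic $p$, then $\varphi$ is true in an infinite field of characteristic $p$ which is not large.
\end{thmD}

The number of extensions of a given degree can be prescribed by such a sentence (Corollary~\ref{cor:bounded}).
So every truncation of Koenigsmann's conjecture to finitely many degrees is false.
For instance, for each $n$ there is an infinite non-large field with exactly one extension of each degree $\le n$, over which all absolutely irreducible plane curves of degree $\le n$ have points.

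\medskip
The curves we use are wound unipotent groups, that is, non-trivial forms of the additive group, as classified by Russell~\cite{Russell}.
Oesterl\'e~\cite{Oesterle} proved that wound groups of small dimension have finitely many points over global function fields, and Voloch~\cite{Voloch} proved finiteness theorems for curves that change genus.
Bounding poles by the principal part of an additive equation, as we do in Section~\ref{sec:local}, is the standard method in that subject.
The usual estimate loses a constant at each ramified place, and in an infinite tower these losses add up.
What we add is a choice of group for which the estimate is exact at every divisor at once.
P\'al~\cite{Pal} obstructed solvable points on curves by means of a single valuation.
An obstruction of that kind cannot detect failure of largeness, since henselizations are large.

\subsection*{A note on the title}
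The title is proved here in every odd characteristic.
We do not settle (i) or (iii), and we settle (ii) only in the separable form described above.
All of our fields are imperfect, and the degree of the curve grows with $p$, so nothing survives in an ultraproduct of characteristic zero.
Section~\ref{sec:open} explains why the method stops there.

\section{Conventions and background}\label{sec:background}

Throughout, $p$ is a prime.
Varieties are reduced separated schemes of finite type over a field, and a curve is a variety of pure dimension one.

\subsection{Large fields}
We use two results of Pop; see \cite{pop-embedding} or \cite[\S2]{BSF}.

\begin{fact}\label{fact:large}
\hspace{.0001cm}
\begin{enumerate}[leftmargin=*]
\item A field elementarily equivalent to a large field is large.
\item If $E$ is large and $W$ is a smooth irreducible $E$-variety with an $E$-point, then $W(E)$ is Zariski dense in $W$.
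\end{enumerate}
\end{fact}

\subsection{Function fields and valuations}
Valuations are written additively.
The residue field of a valued field $(L,w)$ is $Lw$.
We write $b \equiv c$ when $w(b - c) > 0$.

\medskip
A \textbf{function field} over $k$ is a finitely generated extension $K/k$ of positive transcendence degree.
A \textbf{model} of $K$ is an integral normal projective $k$-variety with function field $K$.
Models exist, as one sees by normalizing any projective variety with function field $K$.
Each prime divisor $B$ of a model $X$ defines a discrete valuation $v_B$ on $K$, trivial on $k$, with valuation ring $\cO_{X,B}$ and residue field $k(B)$.
If $L/K$ is algebraic, a \textbf{place of $L$ over $X$} is a valuation on $L$ extending some $v_B$.
So $L$ is residually separable over $X$ if $Lw/k(B)$ is separable whenever $w$ extends $v_B$.

\begin{fact}\label{fact:constant}
Let $X$ be a model of $K$, let $L/K$ be algebraic, and let $b \in L$.
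If $w(b) \ge 0$ for all places $w$ of $L$ over $X$, then $b$ is algebraic over $k$.
\end{fact}

\begin{proof}
The integral closure of $\cO_{X,B}$ in $L$ is the intersection of the valuation rings of the extensions of $v_B$.
Hence the minimal polynomial of $b$ over $K$ has coefficients in $\cO_{X,B}$ for every $B$.
By normality these coefficients are regular functions on $X$, and by projectivity they are algebraic over $k$.
\end{proof}

\begin{fact}\label{fact:omega}
Let $M/k$ be a finitely generated field extension in characteristic $p$.
If $M$ is generated over $k$ by $p$th powers of elements of $M$, then $M/k$ is finite and separable.
\end{fact}

Indeed, the hypothesis gives $\Omega_{M/k} = 0$, and \cite[Lemma~090W]{stacks} applies.

\subsection{The prime-to-$p$ closure}
Let $K$ be a field of characteristic $p$, contained in a fixed algebraically closed field.
We let $K^\pc$ be the compositum of the finite Galois extensions of $K$ of degree prime to $p$.
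These extensions form a directed family, so $K^\pc$ is their union.

\begin{lemma}\label{lem:closure}
\hspace{.0001cm}
\begin{enumerate}[leftmargin=*]
\item If $K \subseteq K'$ then $K^\pc \subseteq (K')^\pc$.
\item $K^\pc$ has no proper finite Galois extension of degree prime to $p$.
\item $K^\pc$ has no proper extension of degree less than $p$.
\item If $K$ contains $\Ff_p^{\alg}$ and $p \nmid n$, then every element of $K^\pc$ is an $n$th power.
\item If $K$ is a function field, then $K^\pc$ is residually separable over every model of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $\Gal(LK'/K')$ embeds in $\Gal(L/K)$ when $L/K$ is finite Galois.

\medskip
Let $G = \Gal(K^\sep/K)$ and $H = \Gal(K^\sep/K^\pc)$.
A finite quotient of $G$ has order prime to $p$ if and only if all pro-$p$ subgroups of $G$ have trivial image in it.
So $H$ is the closed subgroup generated by the pro-$p$ subgroups of $G$.
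In particular $H$ is topologically generated by pro-$p$ subgroups, and (2) follows.
An extension of degree less than $p$ is separable and its Galois closure has degree dividing $(p-1)!$, so (2) implies (3).
In the situation of (4), adjoining an $n$th root gives a Galois extension of degree dividing $n$, so (2) implies (4).

\medskip
For (5), let $L/K$ be finite Galois of degree prime to $p$ and let $w$ extend $v_B$.
The formula $[L:K] = efg$ of \cite[Ch.~I, \S7]{Serre} shows that $f = [Lw : k(B)]$ is prime to $p$.
Hence $Lw/k(B)$ is separable.
The residue field of a place of $K^\pc$ is a union of such fields $Lw$.
\end{proof}

\section{A curve whose points are integral}\label{sec:local}

In this section $L$ is a field of characteristic $p$ and $a = (a_0,\ldots,a_N)$ is a tuple from $L$ with $a_0 = 1$ and $N \ge 1$.

\begin{definition}
We let $U_a$ be the closed subscheme of $\Aa^{N+1}$, with coordinates $y_0,\ldots,y_N$, defined by
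\[
y_i^p - a_i y_0^p = y_{i-1} \qquad (i = 1,\ldots,N).
\]
\end{definition}

\begin{lemma}\label{lem:smooth}
The scheme $U_a$ is a smooth curve and a subgroup of $\Gg_a^{N+1}$.
Its only point with $y_0 = 0$ is the origin.
\end{lemma}

\begin{proof}
The defining polynomials $y_i^p - a_i y_0^p - y_{i-1}$ are additive.
Their Jacobian matrix with respect to $y_0,\ldots,y_{N-1}$ is minus the identity, so the projection $y_N \colon U_a \to \Aa^1$ is \'etale.
If $y_0 = 0$ then $y_i^p = y_{i-1}$ for each $i \geq 1$, and all coordinates vanish by induction.
\end{proof}

Now let $w$ be a valuation on $L$, and put
\[
\mu_w(a) = \min\{ w(a_0),\ldots,w(a_N)\}.
\]
Note that $\mu_w(a) \le 0$ because $a_0 = 1$.

\begin{definition}
Choose $j$ with $w(a_j) = \mu_w(a)$.
We say that $a$ is \textbf{$p$-free at $w$} if for some $i$ the residue of $a_i/a_j$ is not a $p$th power in $Lw$.
\end{definition}

Equivalently, the reduction of the point $(a_0 : \cdots : a_N)$ does not lie in $\Pp^N((Lw)^p)$.
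So the definition does not depend on $j$.
The next lemma says that $p$-freeness rules out cancellation among the leading terms of our equations.
It makes no assumption on the value group.

\begin{lemma}\label{lem:cancel}
Suppose that $a$ is $p$-free at $w$.
Then for all $y_0,\ldots,y_N \in L$ we have
\[
\min_{1 \le i \le N} w(y_i^p - a_i y_0^p) = \min\{ \mu_w(a) + p\,w(y_0),\; p\,w(y_1),\ldots,p\,w(y_N)\}.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the right-hand side.
We may assume that some $y_i$ is non-zero, so $\nu \ne \infty$.
Set $e_i = y_i^p - a_i y_0^p$ for $0 \le i \le N$, and observe that $e_0 = 0$.
Clearly $w(e_i) \ge \nu$ for all $i$.
Suppose towards a contradiction that $w(e_i) > \nu$ for all $i$.

\medskip
If $\nu < \mu_w(a) + p\,w(y_0)$, then some $i \ge 1$ has $w(y_i^p) = \nu < w(a_i y_0^p)$, and so $w(e_i) = \nu$.
This is excluded, hence $\nu = \mu_w(a) + p\,w(y_0)$.
Choose $j$ with $w(a_j) = \mu_w(a)$ and put $c = a_j y_0^p$, so that $w(c) = \nu$.
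Dividing $e_i$ by $c$ gives
\[
y_i^p/c \equiv a_i/a_j \qquad (i = 0,\ldots,N).
\]
Taking $i = j$ shows that $y_j^p/c \equiv 1$.
Therefore $(y_i/y_j)^p \equiv a_i/a_j$ for every $i$.
Thus all of the residues of the $a_i/a_j$ are $p$th powers, contrary to $p$-freeness.
\end{proof}

\begin{proposition}\label{prop:integral}
Suppose that $a$ is $p$-free at $w$ and $(y_0,\ldots,y_N) \in U_a(L)$.
Then $w(y_0) \ge 0$.
If $\mu_w(a) < 0$ then $w(y_0) > 0$.
\end{proposition}

\begin{proof}
We may assume that the point is not the origin.
Let $m = \min\{w(y_0),\ldots,w(y_N)\}$, and let $\nu$ be the common value of the two sides in Lemma~\ref{lem:cancel}.
By the equations of $U_a$, the left-hand side is $\min\{w(y_0),\ldots,w(y_{N-1})\}$, so $\nu \ge m$.
Since $\mu_w(a) \le 0$, the right-hand side gives $\nu \le pm$.
Hence $m \le pm$, which forces $m \ge 0$.
It follows that
\[
0 \le \nu \le \mu_w(a) + p\,w(y_0),
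\]
and both claims follow.
\end{proof}

\section{Residually separable extensions are not large}\label{sec:global}

We now prove Theorems~A and~B.
Let $K$ be a function field over a field $k$ of characteristic $p$, and let $X$ be a model of $K$.
Fix a closed embedding $X \subseteq \Pp^r_k$ with homogeneous coordinates $T_0,\ldots,T_r$, where $T_0$ does not vanish identically on $X$.
Let $t_i \in K$ be the restriction of $T_i/T_0$, so $t_0 = 1$ and $K = k(t_1,\ldots,t_r)$.
Define a tuple $a$ as follows.
\begin{itemize}[leftmargin=*]
\item If $\dim X \ge 2$, let $a = (t_0,\ldots,t_r)$.
\item If $\dim X = 1$ and $k$ is imperfect, choose $c \in k \setminus k^p$ and let $a = (t_0,\ldots,t_r,ct_0,\ldots,ct_r)$.
\end{itemize}
We assume for the rest of this section that one of these two cases holds.

\begin{lemma}\label{lem:free}
If $L/K$ is residually separable over $X$, then $a$ is $p$-free at every place of $L$ over $X$.
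\end{lemma}

\begin{proof}
An element of $k(B)$ which is not a $p$th power does not become one in a separable algebraic extension.
It therefore suffices to show that $a$ is $p$-free at each $v_B$.

\medskip
Choose $j$ such that the generic point of $B$ lies in the affine chart $T_j \ne 0$.
Then all $t_i/t_j$ lie in $\cO_{X,B}$, so $v_B(t_j) = \mu_{v_B}(a)$, and the residues of the $t_i/t_j$ generate $k(B)$ over $k$.
Suppose that $a$ is not $p$-free at $v_B$.
Then these residues are $p$th powers in $k(B)$, and Fact~\ref{fact:omega} shows that $k(B)/k$ is finite and separable.
In particular $\dim X = 1$, and we are in the second case.
Now $c = ct_j/t_j$ is also a $p$th power in $k(B)$.
This is impossible, as $c \notin k^p$ and $k(B)/k$ is separable.
\end{proof}

Together with Lemma~\ref{lem:smooth}, the following is Theorem~B.

\begin{theorem}\label{thm:main}
If $L/K$ is residually separable over $X$, then $U_a(L) = \{0\}$.
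\end{theorem}

\begin{proof}
Let $(y_0,\ldots,y_N) \in U_a(L)$.
By Lemma~\ref{lem:free} and Proposition~\ref{prop:integral} we have $w(y_0) \ge 0$ for every place $w$ of $L$ over $X$.
So $y_0$ is algebraic over $k$ by Fact~\ref{fact:constant}.

\medskip
Some $t_i$ is transcendental over $k$.
By Fact~\ref{fact:constant} again, there is a place $w$ of $L$ over $X$ with $w(t_i) < 0$.
Then $\mu_w(a) < 0$, and Proposition~\ref{prop:integral} gives $w(y_0) > 0$.
But $w$ is trivial on $k$, hence on all elements algebraic over $k$.
Therefore $y_0 = 0$, and the point is the origin by Lemma~\ref{lem:smooth}.
\end{proof}

\begin{corollary}\label{cor:between}
No field $F$ with $K \subseteq F \subseteq K^\pc$ is large.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:closure}(5) and Theorem~\ref{thm:main}, the smooth curve $U_a$ has exactly one $F$-point.
\end{proof}

\begin{proof}[Proof of Theorem~A]
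Take $K = k(s,t)$, $X = \Pp^2_k$, and $a = (1,s,t)$, so that $T = K^\pc$.
The curve $U_a$ is given by
\[
y_1^p - s y_0^p = y_0, \qquad y_2^p - t y_0^p = y_1.
\]
Substituting the second equation into the first identifies $U_a$ with the plane curve
\[
y_2^{p^2} = y_0 + s y_0^p + t^p y_0^{p^2}.
\]
So the first assertion follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:closure}(5).
Parts (1) and (2) are contained in Lemma~\ref{lem:closure}.
For (3), let $T' = T(b_1,\ldots,b_m)$ be a finite extension of $T$, and put $K' = K(b_1,\ldots,b_m)$.
Then $K'$ is a function field of transcendence degree two over $k$, and $K' \subseteq T' \subseteq (K')^\pc$ by Lemma~\ref{lem:closure}(1).
Apply Corollary~\ref{cor:between} to $K'$.
\end{proof}

\begin{corollary}\label{cor:C}
Let $\varphi$ be a sentence in the language of rings which is true in $\Cc$.
Then for all but finitely many $p$, the sentence $\varphi$ is true in the non-large field $\Ff_p(s,t)^\pc$.
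\end{corollary}

\begin{proof}
The theory of $\Cc$ is axiomatized by the field axioms, the sentences $n \ne 0$ for $n \ge 1$, and the sentences saying that monic polynomials of degree $n$ have roots.
By compactness $\varphi$ follows from finitely many of these, and by Theorem~A(1) those finitely many hold in $\Ff_p(s,t)^\pc$ once $p$ is large.
\end{proof}

Since $U_a$ is a group of exponent $p$, one can add a $p$-extension on top of the extensions in Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:nil}
No Galois extension of $K$ with pronilpotent Galois group is large.
\end{corollary}

\begin{proof}
It suffices to show that $U_a(M) = \{0\}$ when $M/K$ is finite Galois with nilpotent group.
Let $P$ be the Sylow $p$-subgroup, which is normal, and let $L$ be its fixed field.
Then $L \subseteq K^\pc$, so $U_a(L) = \{0\}$.
The $P$-orbit of a non-zero point of $U_a(M)$ would span a non-zero finite $\Ff_p$-vector space.
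The $p$-group $P$ would fix a non-zero vector in this space, giving a non-zero point of $U_a(L)$.
\end{proof}

\section{Hensel's lemma in bounded degree}\label{sec:hensel}

Let $k$ be a field of characteristic $p$.
Choose $s \in k[[t]]$ transcendental over $k(t)$, such as $\sum_{n \ge 1} t^{n!}$.
Working in an algebraic closure of $k(\!(t)\!)$, define
\[
F_k = k(s,t)^\pc \cap k(\!(t)\!), \qquad R_k = F_k \cap k[[t]].
\]
The next result is Theorem~C.

\begin{theorem}\label{thm:hensel}
The ring $R_k$ is a discrete valuation ring with residue field $k$ and fraction field $F_k$, and $F_k$ is not large.
If $f \in R_k[x]$ has degree less than $p$, then every simple root in $k$ of the reduction of $f$ lifts to a root of $f$ in $R_k$.
\end{theorem}

\begin{proof}
As $k(t) \subseteq F_k \subseteq k(\!(t)\!)$, the $t$-adic valuation on $F_k$ has value group $\Zz$, residue field $k$, and valuation ring $R_k$.
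By Corollary~\ref{cor:between}, $F_k$ is not large.
A simple root of the reduction of $f$ lifts to a root $b \in k[[t]]$ by the usual Hensel's lemma.
Then $b$ has degree less than $p$ over $k(s,t)^\pc$, so it lies in that field by Lemma~\ref{lem:closure}(3).
Hence $b \in R_k$.
\end{proof}

We recall the Ax--Kochen--Ershov theorem~\cite{AK,Ershov}.

\begin{fact}\label{fact:AKE}
Two henselian valued fields of residue characteristic zero are elementarily equivalent if they have elementarily equivalent residue fields and elementarily equivalent value groups.
\end{fact}

\begin{corollary}\label{cor:AK}
Let $\varphi$ be a sentence in the language of rings.
The following hold for all but finitely many $p$.
\begin{enumerate}[leftmargin=*]
\item For every field $k$ of characteristic $p$, we have $k(\!(t)\!) \models \varphi$ if and only if $F_k \models \varphi$.
\item We have $\Qq_p \models \varphi$ if and only if $F_{\Ff_p} \models \varphi$.
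\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that (1) fails for infinitely many $p$, and choose a counterexample $k_p$ for each of them.
Take ultraproducts of the valued fields $F_{k_p}$ and $k_p(\!(t)\!)$ with respect to a non-principal ultrafilter on these primes.
The two ultraproducts have the same value group and the same residue field, which has characteristic zero.
Both are henselian, the first because Theorem~\ref{thm:hensel} gives Hensel's lemma in any fixed degree for almost all $p$.
They disagree on $\varphi$, contradicting Fact~\ref{fact:AKE}.
The same argument, with $\Qq_p$ in place of $k_p(\!(t)\!)$, proves (2).
\end{proof}

\section{Non-large models of $\exists\forall\exists$-sentences}\label{sec:sentences}

We prove Theorem~D by closing $k(s,t)$ under witnesses inside a given large field.
An arbitrary witness could generate an algebraic extension of enormous degree.
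The point is that largeness lets us replace it by a witness which is algebraic of bounded degree over a purely transcendental extension.

\medskip
Fix a quantifier-free formula $\psi(x,y)$ in the language of rings, where $y = (y_1,\ldots,y_n)$.
Let $L \subseteq E$ be fields and let $c$ be a tuple from $L$ of the same length as $x$.

\begin{definition}
A \textbf{chart of degree $d$} for $\psi(c,y)$ consists of an integer $0 \le m \le n$ and polynomials $g,h,r_1,\ldots,r_n \in L[u_1,\ldots,u_m,z]$ of total degree at most $d$, with $g$ monic in $z$, such that the variety
\[
W = \{ g = 0,\ h \cdot \partial g/\partial z \ne 0 \} \subseteq \Aa^{m+1}
\]
has an $E$-point, and $\psi(c, r_1(q)/h(q),\ldots,r_n(q)/h(q))$ holds for all $q \in W(E)$.
\end{definition}

\begin{lemma}\label{lem:chart}
There is $d$, depending only on $\psi$, with the following property.
If $L \subseteq E$ have characteristic $p > d$ and $\psi(c,y)$ has a solution in $E$, then $\psi(c,y)$ has a chart of degree $d$.
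\end{lemma}

\begin{proof}
We first show that in characteristic zero there is a chart of some degree.
Let $b \in E^n$ be a solution.
Write $L(b) = L(\xi,\zeta)$, where $\xi = (\xi_1,\ldots,\xi_m)$ is a transcendence basis over $L$ and $\zeta$ is a primitive element over $L(\xi)$.
After multiplying $\zeta$ by a non-zero element of $L[\xi]$, we may assume that it is integral over $L[\xi]$.
Its minimal polynomial is then $g(\xi,z)$ for some $g \in L[u,z]$ which is monic in $z$.
We have $\partial g/\partial z\,(\xi,\zeta) \ne 0$.
Division with remainder shows that every polynomial in $L[u,z]$ vanishing at $(\xi,\zeta)$ is a multiple of $g$.

\medskip
Write $b_i = r_i^0(\xi,\zeta)/h^0(\xi,\zeta)$ with $r_i^0, h^0 \in L[u,z]$ and $h^0(\xi,\zeta) \neq 0$.
The formula $\psi(c,y)$ is a boolean combination of equations $f_j(y) = 0$ with $f_j \in L[y]$.
For $e$ sufficiently large, each
\[
F_j = (h^0)^e \, f_j(r_1^0/h^0,\ldots,r_n^0/h^0)
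\]
lies in $L[u,z]$.
If $f_j(b) = 0$ then $g$ divides $F_j$.
Let $H$ be the product of the $F_j$ with $f_j(b) \ne 0$, and put $h = h^0 H$ and $r_i = r_i^0 H$.
Then $(\xi,\zeta) \in W(E)$.
Moreover, for any $q \in W(E)$, the polynomial $f_j$ vanishes at $(r_1(q)/h(q),\ldots,r_n(q)/h(q))$ if and only if it vanishes at $b$.
So we have a chart.

\medskip
Now work in the language of rings with a unary predicate for $L$ and constants for $c$.
The existence of a chart of degree $d$ is expressed by a sentence $\theta_d$, and $\theta_d$ implies $\theta_{d+1}$.
We have shown that the theory of pairs of fields $L \subseteq E$ with $c$ in $L$ is inconsistent with the sentences
\[
\exists y \, \psi(c,y), \qquad \ell \ne 0 \ \ (\ell \text{ prime}), \qquad \neg\theta_d \ \ (d \ge 1).
\]
By compactness it is inconsistent with finitely many of them.
Take $d$ larger than all primes and indices that occur.
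\end{proof}

\begin{lemma}\label{lem:witness}
Let $d$ be as in Lemma~\ref{lem:chart}.
Suppose that $E$ is a large $\aleph_1$-saturated field of characteristic $p > d$, that $L$ is countable, and that $\psi(c,y)$ has a solution in $E$.
Then it has a solution in a subfield $L(\xi,\zeta)$ of $E$, where $\xi$ is a finite tuple algebraically independent over $L$ and $\zeta$ is algebraic of degree less than $p$ over $L(\xi)$.
\end{lemma}

\begin{proof}
Take a chart of degree $d$.
The projection $W_E \to \Aa^m_E$ to the $u$-coordinates is \'etale, as $\partial g/\partial z$ does not vanish on $W$.
So $W_E$ is smooth and each of its irreducible components dominates $\Aa^m_E$.
One component has an $E$-point, and by Fact~\ref{fact:large}(2) its $E$-points are Zariski dense.
Hence for every non-zero $f \in L[u]$ there is $(\xi,\zeta) \in W(E)$ with $f(\xi) \ne 0$.
There are only countably many such $f$.
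By saturation some $(\xi,\zeta) \in W(E)$ has $\xi$ algebraically independent over $L$.
The element $\zeta$ is a root of the monic polynomial $g(\xi,z)$, which has degree at most $d < p$.
The chart provides a solution of $\psi(c,y)$ in $L(\xi,\zeta)$.
\end{proof}

\begin{proof}[Proof of Theorem~D]
Let $\varphi$ be $\exists w \,\forall x \,\exists y \,\psi(w,x,y)$.
Take $d$ from Lemma~\ref{lem:chart}, treating $(w,x)$ as the parameter variables.
Let $E$ be an infinite field of characteristic $p > d$ satisfying $\varphi$.
If $E$ is not large there is nothing to prove.
Otherwise, by Fact~\ref{fact:large}(1) we may assume that $E$ is large and $\aleph_1$-saturated.
Choose a tuple $c$ with $E \models \forall x \,\exists y\, \psi(c,x,y)$, and let $k_0 = \Ff_p(c)$.
Since $E$ is uncountable, there are $s,t \in E$ algebraically independent over $k_0$.

\medskip
We work in $E^\alg$.
Call a pair $(k,L)$ of countable subfields of $E$ \emph{admissible} if $k_0 \subseteq k$, the elements $s,t$ are algebraically independent over $k$, and
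\[
k(s,t) \subseteq L \subseteq k(s,t)^\pc.
\]
The pair $(k_0,k_0(s,t))$ is admissible.
By Lemma~\ref{lem:closure}(1), the union of a countable chain of admissible pairs is admissible.

\medskip
Let $(k,L)$ be admissible and let $e$ be a tuple from $L$ of the same length as $x$.
Lemma~\ref{lem:witness} gives a solution of $\psi(c,e,y)$ in a field $L(\xi,\zeta)$.
We claim that $(k(\xi),L(\xi,\zeta))$ is admissible.
As $\xi$ is algebraically independent over $k(s,t)$, the elements $s,t$ are algebraically independent over $k(\xi)$.
By Lemma~\ref{lem:closure}(1) we have $L(\xi) \subseteq k(\xi)(s,t)^\pc$.
Then $\zeta$ has degree less than $p$ over $k(\xi)(s,t)^\pc$, so it lies in this field by Lemma~\ref{lem:closure}(3).
This proves the claim.

\medskip
Treating the countably many tuples $e$ from $L$ in turn, we extend $(k,L)$ to an admissible pair $(k',L')$ such that $\psi(c,e,y)$ has a solution in $L'$ for every $e$ from $L$.
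Repeat this $\omega$ times, starting from $(k_0,k_0(s,t))$, and let $(k_\omega,F)$ be the union.
Since $\psi$ is quantifier-free, $F \models \forall x \,\exists y\, \psi(c,x,y)$, and so $F \models \varphi$.
Finally $k_\omega(s,t) \subseteq F \subseteq k_\omega(s,t)^\pc$, so $F$ is infinite and is not large by Corollary~\ref{cor:between}.
\end{proof}

We apply this to Koenigsmann's conjecture.
Extensions are counted up to isomorphism over the base field.

\begin{corollary}\label{cor:bounded}
Fix $n \ge 1$.
\begin{enumerate}[leftmargin=*]
\item Fix natural numbers $N_1,\ldots,N_n$ and let $p$ be sufficiently large.
If some infinite field of characteristic $p$ has exactly $N_i$ extensions of degree $i$ for each $i \le n$, then so does some infinite non-large field of characteristic $p$.
\item For all sufficiently large $p$ there is an infinite non-large field of characteristic $p$ which has exactly one extension of each degree $\le n$, and over which every absolutely irreducible plane curve of degree $\le n$ has a rational point.
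\end{enumerate}
\end{corollary}

\begin{proof}
Take $p > n$, so that extensions of degree at most $n$ are simple.
A field $E$ has exactly $N_i$ extensions of degree $i$ if and only if there are monic $f_1,\ldots,f_{N_i} \in E[x]$ of degree $i$ such that:
\begin{itemize}[leftmargin=*]
\item each $f_j$ is irreducible, and $f_j$ has no root in $E[x]/(f_{j'})$ for $j \ne j'$;
\item every monic polynomial of degree $i$ is reducible or has a root in some $E[x]/(f_j)$.
\end{itemize}
The first condition is universal in the coefficients of the $f_j$, and the second is $\forall\exists$.
Finite conjunctions of $\exists\forall\exists$-sentences are equivalent to $\exists\forall\exists$-sentences, so (1) follows from Theorem~D.

\medskip
By quantifier elimination for algebraically closed fields, absolute irreducibility is a quantifier-free condition on the coefficients of a polynomial.
So the statement about plane curves in (2) is $\forall\exists$.
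An infinite ultraproduct of finite fields of characteristic $p$ has both properties in (2), the second by the Weil bound.
Apply Theorem~D again.
\end{proof}

\section{Open problems}\label{sec:open}

Our argument needs valuations with imperfect residue field.
Perfect fields of characteristic $p$ have none, and the divisors of a variety in characteristic zero provide none.
The following standard observation shows that bounded fields of characteristic $p$ have no non-trivial ones either.
So the method cannot refute Koenigsmann's conjecture itself.

\begin{proposition}\label{prop:limit}
Let $F$ be a field of characteristic $p$ with a non-trivial valuation $w$ whose residue field is imperfect.
Then $F$ has infinitely many Galois extensions of degree $p$.
\end{proposition}

\begin{proof}
Choose a unit $b$ whose residue is not a $p$th power, and a non-zero $\pi$ with $w(\pi) > 0$.
By Artin--Schreier theory it suffices to show that the elements $b\pi^{-pi}$, for $i \ge 1$, are $\Ff_p$-linearly independent modulo $\{y^p - y : y \in F\}$.
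Suppose that $y^p - y = \sum_{i=1}^m \lambda_i b \pi^{-pi}$ with $\lambda_i \in \Ff_p$ and $\lambda_m \ne 0$.
Then $w(y) = -m\,w(\pi)$.
Multiplying by $\pi^{pm}$ gives $(y\pi^m)^p \equiv \lambda_m b$, which contradicts the choice of $b$.
\end{proof}

\begin{question}\label{q:zero}
Is there a quadratically closed field of characteristic zero which is not large?
Does Theorem~D hold in characteristic zero?
\end{question}

A positive answer to either part would solve problem (iii) from the introduction.
Theorem~A shows that a negative answer to the first part would have to use the hypothesis $p \ne 0$ for every odd prime $p$.

\begin{question}\label{q:perfect}
Is the perfect closure of $\Ff_p^{\alg}(s,t)^\pc$ large?
\end{question}

This field has divisible multiplicative group, so a negative answer would settle problem (ii) as it was originally posed.
The curve of Theorem~A is of no use here, as it becomes rational over the perfect closure.

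\begin{question}\label{q:global}
For odd $p$, is the quadratic closure of $\Ff_p(t)$ large?
Is the maximal prosolvable extension of $\Ff_p(s,t)$ large?
\end{question}

The first field in Question~\ref{q:global} falls in the one case excluded from Theorem~B.
The second has no Artin--Schreier extensions, so Proposition~\ref{prop:limit} puts it beyond Theorem~B as well.

\end{document}
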